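\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\HH{\mathbf{H}}
\newcommand\II{\mathbf{I}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fk{\mathfrak{k}}
\newcommand\fr{\mathfrak{r}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{A sharp nilpotent Freiman dimension lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
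We show that a set of doubling $K$ in a simply-connected nilpotent Lie group, of any dimension and class, lies in $K^{O(\log(1/\eps))}$ cosets of a connected subgroup of dimension at most $(1+\eps)\log_2K$. The exponent $\log(1/\eps)$ is best possible up to a constant factor, even for $K$-approximate groups.
\end{abstract}

\maketitle

\section{Introduction}

Freiman's dimension lemma \cite[Theorem 5.20]{tv} says that a finite subset $A$ of a real vector space with $|A+A|\leq K|A|$ spans an affine subspace of dimension $O(K)$. Freiman and Bilu found that the dimension drops to about $\log K$ if several parallel subspaces are allowed. (Throughout, $K\geq2$ and $\log$ is to base $2$.) Green and Tao \cite{gt} obtained dimension $\log K+1$ with $\exp(K^{O(1)})$ subspaces. Gowers, Green, Manners and Tao \cite{ggmt} obtained dimension $O(\log K)$ with $K^{O(1)}$ subspaces.

A \emph{$K$-approximate subgroup} is a finite symmetric set $A\ni1$ such that $A^2\subseteq FA$ for some symmetric $F\subseteq A^3$ with $|F|\leq K$. Breuillard, Green and Tao \cite{bgt} proved that a $K$-approximate subgroup of a simply-connected nilpotent Lie group lies in $K^{2+29K^9}$ cosets of a connected subgroup of dimension at most $K^9$. Their general structure theorem \cite{bgt-structure} gives dimension $O(\log K)$, with an ineffective number of cosets. Tointon extended \cite{bgt} to residually nilpotent groups \cite{tointon-res}, and proved quasipolynomial bounds when the class is fixed \cite{tointon-polylog}. Very recently Jing and Tran \cite{jt} announced a structure theorem in all groups, with the sharp rank $\log K$ and $\exp(\log^{O(1)}K)$ translates. They report independent quasipolynomial bounds by Gupta; see also \cite{quant}.

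In this paper we determine how the number of cosets in the theorem of \cite{bgt} depends on the constant in front of $\log K$ in the dimension.

\begin{theorem}\label{main}
Let $G$ be a simply-connected nilpotent Lie group, and let $A\subseteq G$ be a finite set with $|A^2|\leq K|A|$, for instance a $K$-approximate subgroup. Let $0<\eps\leq\frac12$. Then $A$ is contained in the union of $K^{O(\log(1/\eps))}$ left cosets of a closed connected subgroup of dimension at most $(1+\eps)\log K$.
\end{theorem}

The implied constant is absolute and effective. For fixed $\eps$ the number of cosets is polynomial in $K$. Taking $\eps=1/(2\log K)$ gives dimension $\log K+1$ with $K^{O(\log\log 2K)}$ cosets. If $K$ is an integer, as one may assume for approximate groups, then $\eps=K^{-3}$ gives dimension $\lfloor\log K\rfloor$ with $K^{O(\log K)}$ cosets. The boxes $\{-N,\dots,N\}^n$ show that the dimension cannot be lowered further.

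One might hope to have dimension $\log K$ and polynomially many cosets at once. This is impossible, and the exponent in Theorem \ref{main} has the right order.

\begin{theorem}\label{lower}
There is $c_0>0$ with the following property. If $K$ is large and $(\log\log K)^{-1/2}\leq\eps\leq c_0$, then some $\R^n$ contains a $K$-approximate subgroup which meets at least $K^{c_0\log(1/\eps)}$ cosets of every subspace of dimension at most $(1+\eps)\log K$.
\end{theorem}

For much smaller $\eps$ a gap remains. At dimension $\log K+1$ the best exponent of $K$ lies between constant multiples of $\log\log\log K$ and $\log\log K$, and we do not determine it.

\begin{corollary}\label{cor}
Let $G$ be a residually-\textup{(}torsion-free nilpotent\textup{)} group, let $A\subseteq G$ be finite with $|A^2|\leq K|A|$, and let $0<\eps\leq\frac12$. Then $A$ is contained in $K^{O(\log(1/\eps))}$ left cosets of a nilpotent subgroup whose Hirsch length, and hence class, is at most $(1+\eps)\log K$.
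\end{corollary}

We place $A$ in a $2$-adic Lie lattice and shrink the lattice until a large piece of $A$ is well distributed in it. In the abelian case this scheme is due to Green, Manners and Tao \cite{gmt}, and like them we rely on the polynomial Freiman--Ruzsa theorem. Two further ideas are needed. The constant $1$ in front of $\log K$ comes from Lemma \ref{ball}. This lemma uses the uniqueness of square roots, and is modelled on Ball's inequality for Brascamp--Lieb constants (see \cite[\S6]{bcct}) and on the Katz--Koester inclusion \cite{kk}. Independence of the class comes from Lemmas \ref{lie} and \ref{step}. The first of these was suggested by Thompson's argument on $d$-maximal $p$-groups (see \cite{gk}).

Section \ref{facts} collects notation and quoted results, and Section \ref{sec-ball} contains the key inequality. Sections \ref{sec-regular} and \ref{sec-good} treat well-distributed pairs of sets, and Section \ref{sec-find} finds such a pair. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{end}, and Theorem \ref{lower} in Section \ref{sec-lower}.

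\section{Basic facts on lattices and entropy}\label{facts}

We identify $G$ with its Lie algebra by the exponential map. Then $x^2=2x$, so square roots are unique. Write $\{x,y\}=\frac14[x,y]$, where $[\ ,\ ]$ is the Lie bracket, and let $\Z_{(2)}$ be the ring of rationals with odd denominator.

\begin{definition}
A \emph{powerful lattice} is a finitely generated $\Z_{(2)}$-submodule $L\subseteq G$ which is closed under $\{\ ,\ \}$. We write $n$ for its rank, $N_t=2^tL$, and $\fl=L/2L$.
\end{definition}

Thus $\fl$, with the bracket $\{\ ,\ \}$, is a nilpotent Lie algebra of dimension $n$ over $\F_2$. The real span of $L$ is a closed connected subgroup of dimension at most $n$. By nilpotence, every finite set lies in a smallest powerful lattice, spanned by its iterated brackets. The next lemma is standard (compare \cite[Chapter 9]{ddms}).

\begin{lemma}\label{lattice}
A powerful lattice $L$ is a subgroup of $G$, and each $N_t$ is normal in $L$. Moreover:
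\begin{enumerate}
\item[(i)] $N_t/N_{t+2}$ is central in $L/N_{t+2}$, and $2^tx\mapsto x+2L$ identifies the group $N_t/N_{t+1}$ with $(\fl,+)$;
\item[(ii)] with these identifications, the squaring map $N_t/N_{t+1}\to N_{t+1}/N_{t+2}$ is the identity, and the group commutator $L/N_1\times L/N_1\to N_2/N_3$ is $\{\ ,\ \}$;
\item[(iii)] the preimage in $L$ of a subalgebra of $\fl$ is a powerful lattice.
\end{enumerate}
\end{lemma}

\begin{proof}
The terms of degree $j$ in the Baker--Campbell--Hausdorff formula have coefficients in $2^{1-j}\Z_{(2)}$ \cite[II, \S8]{bourbaki}. In terms of $\{\ ,\ \}$, their coefficients lie in $2^{j-1}\Z_{(2)}$. So for $x\in L$ and $y\in N_t$, both $xy-x$ and $(x+y)x^{-1}$ lie in $y+N_{t+1}$. Also $xyx^{-1}=e^{\operatorname{ad}x}y\in y+4\{x,y\}+N_{t+3}$. These relations give everything except (iii), which is immediate.
\end{proof}

A \emph{pair} $(A,B)$ consists of two finite non-empty subsets of $G$. We always let $X,Y$ be independent uniform elements of $A,B$. With $\HH$ denoting entropy and $\II$ mutual information, put
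\[ s=\tfrac12\log(|A||B|),\qquad k=\log|AB|-s,\qquad d=\HH(XY)-s.\]
Then $0\leq d\leq k$. Let $\Gamma$ be the group generated by $A^{-1}A\cup BB^{-1}$, and $L$ the smallest powerful lattice containing it. Let $V$ be the image of $\Gamma$ in $\fl$, and put $q=\log[\Gamma N_2:N_2]$. By Lemma \ref{lattice}(iii), $V$ generates $\fl$. None of these data change on passing to $(gA,Bh)$. When studying a given pair we may therefore assume that $1\in A\cap B$, so that $A,B\subseteq\Gamma$.

A \emph{subpair} is a pair $(A',B')$ with $A'\subseteq A$ and $B'\subseteq B$. Its data are written $s',k',d',\Gamma',L',q'$, and its \emph{cost} is $c=s-s'$. The set $A'$ lies in a left coset of $\Gamma'$, and $B'$ in a right coset. A \emph{dissection} is a partition of $A\times B$ into sets $A'\times B'$. We regard the piece $\omega$ containing $(X,Y)$ as a random subpair. Then
\begin{equation}\label{info}
\HH(\omega)=2\E c,\qquad \II(XY;\omega)=\E c+d-\E d'.
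\end{equation}
For a normal subgroup $N$ of $L$, put
\[ d_N=\HH(XYN)-\tfrac12\HH(XN)-\tfrac12\HH(YN),\qquad d_t=d_{N_t}.\]

\begin{lemma}\label{fibring}
The dissection into pieces $(A\cap xN)\times(B\cap yN)$ satisfies $\E k'\leq k-d_N$ and $\E d'\leq d-d_N$.
\end{lemma}

\begin{proof}
Here $2\E c=\HH(XN)+\HH(YN)$, and $\omega$ determines $XYN$. The second bound follows from \eqref{info}. For the first, choose $Z$ uniformly in $A'B'$. Then $\log|AB|\geq\HH(Z)\geq\HH(XYN)+\E\log|A'B'|$.
\end{proof}

The second bound is the usual fibring inequality, and it holds for independent random variables in any group. In particular $d_N\leq d_{N'}\leq d$ when $N'\subseteq N$.

In an abelian group, the Ruzsa distance is $\rho[X;Y]=\HH(X-Y)-\frac12\HH(X)-\frac12\HH(Y)$, computed with independent copies. Inside $\rho$, a subgroup stands for its uniform distribution. The distance satisfies the triangle inequality, and $|\HH(X)-\HH(Y)|\leq2\rho[X;Y]$. The entropy of $X$ modulo a subgroup $U$ is at most $2\rho[X;U]$. See \cite{gmt,ggmt} for these facts.

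\begin{theorem}[{\cite[Theorem 1.3]{ggmt2}}]\label{pfr}
If $X,Y$ are random variables in a finite abelian group of exponent dividing $4$, then there is a subgroup $U$ with $\rho[X;U],\rho[Y;U]=O(\rho[X;Y])$.
\end{theorem}

Finally, for a subspace $M\subseteq\fl$ define the analytic rank
\[ \alpha(M)=-\log\PP_{x,y\in V}(\{x,y\}\in M).\]
By fixing $x$, one sees that
\begin{equation}\label{lip}
\alpha(M')\leq\alpha(M)\leq\alpha(M')+\dim M'/M\qquad(M\subseteq M').
\end{equation}

\begin{lemma}\label{slice}
There is an absolute constant $C_0$ such that, for every $M$, some subspace $U\subseteq V$ satisfies
\[ \dim(M+\{U,U\})/M+2\dim V/U\leq C_0\alpha(M).\]
\end{lemma}

\begin{proof}
A trilinear form over $\F_2$ of analytic rank $\alpha$ has slice rank $O(1+\alpha)$ \cite[Theorem 1.2]{lampert}; see also \cite{akz,cm}. That is, it vanishes on a product of three subspaces of total codimension $O(1+\alpha)$. Apply this to the form $\xi(\{x,y\})$ on $V\times V\times(\fl/M)^*$, and intersect the first two subspaces. Unless the form is zero, $\alpha(M)\geq\log\frac43$.
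\end{proof}

\section{A combinatorial analogue of an inequality of Ball}\label{sec-ball}

The next lemma says roughly that a pair which is well distributed in $L$ has a subpair of cost $O(k)$ with $k'\leq2k-n$. So a positive value of $n-k$ can be doubled at cost $O(k)$. This is the source of the factor $\log(1/\eps)$.

\begin{lemma}\label{ball}
For every pair and every $t\geq0$ there is a random subpair, whose cost satisfies $\E2^c\leq2^{k+(t+1)n}$ and whose value $k'_t$ of $k'$ satisfies
\[ 2k\geq\E k'_t+\HH(XN_t)+e_{t+1}-2e_t,\qquad\text{where } e_t=\HH(XN_t\mid XY).\]
\end{lemma}

\begin{proof}
Put $U=XY$ and $e=e_{t+1}-e_t$. Let $X_1,X_2$ be conditionally independent copies of $X$ given $(U,XN_t)$, and set
\[ A_i=A\cap UB^{-1}\cap X_iN_{t+1},\qquad (A',B')=(A_1,A_2^{-1}U).\]
This is a subpair. Each $|A_i|$ is distributed as the size of the fibre containing $(X,Y)$ of the map $(x,y)\mapsto(xy,xN_{t+1})$ on $A\times B$. Hence
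\begin{equation}\label{size}
2s=\HH(U)+e_{t+1}+\E s'.
\end{equation}
That map has at most $2^{(t+1)n}|AB|$ fibres, so by Cauchy--Schwarz $\E2^c\leq2^s\,\E|A_1|^{-1}\leq2^{k+(t+1)n}$.

Given $U,X_1,X_2$, choose $Z$ uniformly in $A'B'$, and put $Z^*=UZ^{-1}U$. If $Z=a_1a_2^{-1}U$ with $a_i\in A_i$, then $Z^*=a_2a_1^{-1}U$. So $Z$ and $Z^*$ both lie in $AB$. They agree modulo $N_{t+1}$, because $a_1a_2^{-1}\in N_t$ and $Z=(a_1a_2^{-1})^2Z^*$. Together they determine $U$, because $(UZ^{-1})^2=Z^*Z^{-1}$. Therefore
\[ 2\log|AB|\geq\HH(Z)+\HH(Z^*)\geq\HH(U)+\HH(Z\mid U)+\HH(ZN_{t+1}).\]
Now $ZN_{t+1}=X_1X_2^{-1}UN_{t+1}$, whose entropy given $(U,X_2)$ is $e$. Also $ZN_t=UN_t$. It follows that
\[ \HH(Z\mid U)\geq e+\E\log|A'B'|,\qquad \HH(ZN_{t+1})\geq\HH(UN_t)+e\geq\HH(XN_t)+e.\]
Substitute these bounds and subtract \eqref{size}.
\end{proof}

We record two consequences. Since $k'_t\geq0$ and $\HH(XN_t)\geq e_t$, we have $e_{t+1}\leq e_t+2k$. Also $e_0=0$ and $\II(X;XY)\leq2d$, so
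\begin{equation}\label{crude}
\HH(XN_t)\leq2(t+1)k.
\end{equation}
Next, average the lemma over $t\geq2$ with weights $2^{1-t}$. The terms $e_{t+1}-2e_t$ telescope to $-e_2\geq-\HH(XN_2)$, and we obtain
\begin{equation}\label{key}
\sum_{t\geq2}2^{1-t}\,\HH(XN_t\mid XN_2)\leq k+\sum_{t\geq2}2^{1-t}(k-\E k'_t).
\end{equation}

\section{Pairs with no large coset}\label{sec-regular}

Let $0<\delta\leq\frac14$, and let $\eta>0$ be sufficiently small in terms of $\delta$. Both will be fixed as absolute constants in the proof of Lemma \ref{step}. Until then, implied constants do not depend on them.

\begin{definition}
A pair is \emph{regular} if it has no dissection, with more than one piece, such that
\begin{equation}\label{reduce}
\E k'\leq k-\eta\E c\qquad\text{and}\qquad\E d'\leq d-\eta\E c.
\end{equation}
\end{definition}

Costs add under refinement. By induction on $|A||B|$, every pair therefore has a dissection into regular pieces which satisfies \eqref{reduce}.

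\begin{lemma}\label{spread}
Let $(A,B)$ be regular, and let $W\supseteq N_2$ be a subgroup of index $2^i$ in $\Gamma N_2$. Then
\begin{enumerate}
\item[(i)] $\HH(XW)\geq i-O(d_W)$;
\item[(ii)] $\PP(X\in xW)\leq2^{-(1-\delta)i}$ for every $x$.
\end{enumerate}
The same holds for $Y$. In particular, by \eqref{crude}, $q=O(k)$.
\end{lemma}

\begin{proof}
Put $h(W)=\frac12(\HH(XW)+\HH(YW))$. We may assume $i\geq1$, so that $h(W)>0$. Regularity and Lemma \ref{fibring} give $d_W\leq\eta h(W)$. Applying Theorem \ref{pfr} to $X$ and $Y^{-1}$ in $\Gamma N_2/W$, we find $W'\supseteq W$ with
\[ h(W')=O(d_W),\qquad \log[W':W]\leq h(W)+O(d_W).\]
As $\eta$ is small, $h(W')\leq h(W)/4$, and so $W'\neq W$. Induction on $i$ now gives $i\leq2h(W)$. Using this bound for $W'$, we get $i\leq h(W)+O(d_W)$. Since $|\HH(XW)-\HH(YW)|\leq2d_W$, this proves (i). It also shows that both entropies are at least $(1-O(\eta))i$.

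Let $A_1=A\cap xW$ have density $p>0$ in $A$. We have just seen that $p<1$. Dissect $A\times B$ into $(A\setminus A_1)\times B$ and the sets $A_1\times(B\cap yW)$. Then
\[ 2\E c\leq p\log(e/p)+p\HH(YW).\]
Pieces of the second kind have disjoint product sets. Hence both $\log|AB|-\E\log|A'B'|$ and $\II(XY;\omega)$ are at least $p\HH(YW)$. So $\E k'-k$ and $\E d'-d$ are at most $\E c-p\HH(YW)$, and regularity forces $p\HH(YW)\leq(1+\eta)\E c$. Consequently $p\leq e\,2^{-(1-O(\eta))i}$, which gives (ii) when $i\geq3/\delta$. When $i<3/\delta$, we have $\HH(XW)\geq i-O(\eta/\delta)$, and (ii) follows from Pinsker's inequality if $\eta$ is small enough.
\end{proof}

We will detect commutators by a variant of Gowers's mixing argument \cite{gowers}.

\begin{lemma}\label{mix}
Let $N_3\subseteq\Delta\subseteq\Gamma N_2$ be a subgroup, and put $D=(\Delta\cap N_2)/N_3\subseteq\fl$. Let $Z_1,Z_2,Z_3$ be independent random elements of $\Gamma N_2$. Suppose that $Z_1$ and $Z_3$ give mass at most $p$ to each coset of $\Delta N_2$. Suppose also that $Z_2$ gives mass at most $[\Gamma N_2:W]^{-3/4}$ to each coset of each subgroup $W$ with $N_2\subseteq W\subseteq\Gamma N_2$. Then
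\[ \PP(Z_1Z_2Z_3\in\Delta)\leq p\,2^{-\alpha(D)/8}.\]
\end{lemma}

\begin{proof}
We work in the finite group $\Gamma N_2/N_3$, in which $N_2/N_3=\fl$ is central. For $\xi\in(\fl/D)^*$, let $\chi$ be the character of $\Delta N_2$ which is trivial on $\Delta$ and equals $(-1)^\xi$ on $\fl$. The induced representation $\pi$ has a unit vector $v$ such that $\langle\pi(g)v,v\rangle$ equals $\chi(g)$ on $\Delta N_2$ and vanishes elsewhere. The average of this function over $\xi$ is $1_\Delta$. With $T_j=\E\pi(Z_j)$, our probability is therefore $\E_\xi\langle T_2T_3v,T_1^*v\rangle$. Expanding the squares shows that $\|T_3v\|^2,\|T_1^*v\|^2\leq p$.

Let $r$ be the rank of the form $\xi(\{x,y\})$ on $V$. The preimage $W$ of its radical has index $2^r$ in $\Gamma N_2$. Let $\sigma$ be an irreducible constituent of $\pi$. If $g\in W$ then $\sigma(g)$ is scalar. Otherwise $\sigma(g)$ is conjugate to $-\sigma(g)$, and has trace zero. The character of $\sigma$ has mean square $1$, so $\dim\sigma=2^{r/2}$. If $Z_2'$ is an independent copy of $Z_2$, then
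\[ \|\E\sigma(Z_2)\|^2\leq\E\operatorname{tr}\sigma(Z_2^{-1}Z_2')\leq2^{r/2}2^{-3r/4}.\]
Thus $\|T_2\|\leq2^{-r/8}$. Since $\E_\xi2^{-r}=2^{-\alpha(D)}$, Jensen's inequality completes the proof.
\end{proof}

\section{A dichotomy for Lie algebras}\label{sec-good}

The subspace $V$ generates $\fl$, but it may do so only through very long brackets. In that case a single bracket already moves it far from some subalgebra.

\begin{lemma}\label{lie}
At least one of the following holds.
\begin{enumerate}
\item[(i)] Every subspace $M\supseteq V$ satisfies $\dim\fl/M\leq C_0\alpha(M)$.
\item[(ii)] Some subalgebra $\fh$ satisfies $1\leq\dim(V+\fh)/\fh\leq2C_0\alpha(V+\fh)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a subspace $U\subseteq V$ minimising
\[ \phi(U)=\dim(U+\{U,U\})+\tfrac32\dim V/U.\]
We claim that $\fh=U+\{U,U\}$ equals the subalgebra $\fk$ generated by $U$. Suppose not. Let $\fk=\fk_1\supseteq\fk_2\supseteq\cdots$ be the lower central series, and let $j$ be maximal with $\fh+\fk_j=\fk$. Take a non-zero $\xi\in\fk^*$ vanishing on $\fh+\fk_{j+1}$. The alternating form $\xi(\{x,y\})$ on $\fk$ is non-zero, because $\fk=U+\fk_2$. Let $2r$ be its rank.

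The radical $\fr$ of this form is a subalgebra by the Jacobi identity, and it contains $\fk_j$. So $\fh+\fr=\fk$, and $\fh\cap\fr$ has codimension $2r$ in $\fh$. On the other hand $U$ is isotropic, so $U'=U\cap\fr$ has codimension at most $r$ in $U$. As $U'+\{U',U'\}\subseteq\fh\cap\fr$, we get $\phi(U')\leq\phi(U)-r/2$. This contradiction proves the claim.

Put $a=\dim(V+\fh)/\fh\leq\dim V/U$. For every $M\supseteq V$, minimality and Lemma \ref{slice} give
\[ \dim\fh+\tfrac32a\leq\phi(U)\leq\dim M+C_0\alpha(M).\]
If $a=0$ then $\fh=\fl$, and (i) follows. Otherwise take $M=V+\fh$ to obtain (ii).
\end{proof}

Call a pair \emph{good} if it is regular and satisfies Lemma \ref{lie}(i). For good pairs we can compare the left side of \eqref{key} with the rank of $L$.

\begin{proposition}\label{digits}
For a good pair and all $t\geq2$,
\[ \HH(XN_t\mid XN_2)\geq(t-2)n-O(t^2d_t).\]
In particular, by \eqref{crude} with $t=3$, $n=O(k)$.
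\end{proposition}

\begin{proof}
Let $t\geq0$ and put $v_t=\HH(XN_{t+1}\mid XN_t)$. Condition $X$ on its coset $xN_t$ and $Y$ on its coset $N_ty$. Then $x^{-1}X$ and $Yy^{-1}$ define random variables $F_x$ and $G_y$ in the abelian group $N_t/N_{t+2}$. The fibring inequality gives $\E_{x,y}\rho[F_x;-G_y]\leq d_{t+2}$. Choose $y_0$ with $\E_x\rho[F_x;-G_{y_0}]\leq d_{t+2}$, and then $x_0$ with $\rho[F_{x_0};-G_{y_0}]\leq d_{t+2}$. Theorem \ref{pfr} and the triangle inequality provide a single subgroup $U_t$ with
\[ \E_x\rho[F_x;U_t],\ \E_y\rho[G_y;U_t]=O(d_{t+2}).\]
By Lemma \ref{spread}(i) we may take $U_0=\Gamma N_2/N_2$.

Let $U_t^-\subseteq\fl$ be the image of $U_t$ in $N_t/N_{t+1}$, and $U_t^+\subseteq\fl$ its intersection with $N_{t+1}/N_{t+2}$. Squaring shows that $U_t^-\subseteq U_t^+$. We apply the fibring inequality again. The law of $XN_{t+1}$ given $XN_t$ is at average distance $O(d_{t+2})$ from $U_t^-$, and the law of $XN_{t+2}$ given $XN_{t+1}$ is at average distance $O(d_{t+2})$ from $U_t^+$. The same is true for $Y$. Hence $v_{t+1}\geq v_t-O(d_{t+2})$, and it suffices to show that $v_2\geq n-O(d_3)$.

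Put $D=U_1^+$, so that $v_2\geq\dim D-O(d_3)$. We have $V=U_0^-\subseteq U_0^+$ and $U_1^-\subseteq D$. The triangle inequality gives $\rho[U_0^+;U_1^-]=O(d_3)$. Therefore
\begin{equation}\label{VD}
\dim(V+D)/D=O(d_3).
\end{equation}

Let $\Delta$ be the preimage of $D$ in $N_2$, a normal subgroup of $L$. Both $\HH(X\Delta\mid XN_2)$ and $\HH(Y\Delta\mid YN_2)$ are $O(d_3)$. So is $\HH(XY\Delta\mid XYN_2)$, since $d_\Delta\leq d_3$. Let $f_1,f_2,f_3$ be the conditional mass functions on $\Gamma N_2/\Delta$ of $X,Y,XY$ given their cosets modulo $N_2$. On cosets of probability zero, choose any conditional law. Take independent $Z_1,Z_2,Z_3$ such that $Z_1,Z_2,Z_3^{-1}$ have laws $2^{-q}f_1,2^{-q}f_2,2^{-q}f_3$ modulo $\Delta$. Let $p_1,p_2$ be the mass functions of $XN_2,YN_2$. Then
\[ \PP(Z_1Z_2Z_3\in\Delta)=2^{-3q}\sum_{x,y}f_1(x)f_2(y)f_3(xy)\geq2^{-3q}\,\E\frac{f_3(XY)}{p_1(X)p_2(Y)}.\]
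By Jensen's inequality and Lemma \ref{spread}(i), this is at least $2^{-q-O(d_3)}$. The $Z_j$ are uniform modulo $N_2$, so Lemma \ref{mix} applies with $p=2^{-q}$ and gives $\alpha(D)=O(d_3)$. As the pair is good, \eqref{lip} shows that $V+D$ has codimension $O(d_3)$. Together with \eqref{VD}, this gives $\dim D\geq n-O(d_3)$.
\end{proof}

\section{A large good subpair}\label{sec-find}

If a regular pair is not good, we cut it along the subalgebra from Lemma \ref{lie}(ii). Either $d$ decreases or $q$ increases, in proportion to the cost. Both quantities are $O(k)$, so the total cost of such cuts will be $O(k)$.

\begin{lemma}\label{step}
There are absolute constants $\delta,\eta,C_1,C_2>0$ such that the following holds with $\Psi=C_1d-C_2q$. If a regular pair is not good, then there are an integer $1\leq a\leq q$ and a dissection into regular pieces with
\[ \E k'\leq k-\eta\E(c-2a)_+\qquad\text{and}\qquad\E\Psi'\leq\Psi-a.\]
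\end{lemma}

\begin{proof}
Take $\fh$ as in Lemma \ref{lie}(ii), and put $M=V+\fh$ and $a=\dim M/\fh$. Let $L_1$ be the preimage of $\fh$ in $L$. Then $W=L_1\cap\Gamma N_2$ has index $2^a$ in $\Gamma N_2$. Dissect by cosets of $W$, at cost $c_1$. Then dissect each piece into regular pieces satisfying \eqref{reduce}, at further cost $c_2$. We have
\begin{equation}\label{twostage}
\E c_1\leq a,\qquad \E k'\leq k-d_W-\eta\E c_2,\qquad \E d'\leq d-\eta\E c_2.
\end{equation}
Throughout this proof, $N_t$ and $\fl$ refer to the original lattice $L$.

For $u\geq0$ we have $u(\log(1/u)-1)_+=O(u\ln u-u+1)$. Put $u=2^a\PP(X\in xW)$ and average over the $2^a$ cosets. The right side becomes $O(a-\HH(XW))=O(d_W)$. Doing the same for $Y$ gives $\E(c_1-a-1)_+=O(d_W)$. For small $\eta$, the first assertion now follows from \eqref{twostage}.

For the second assertion, put $\beta=\delta a+(d-\E d')/\eta$. By \eqref{info} and \eqref{twostage},
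\begin{equation}\label{small}
\HH(\omega)\leq2a+2\beta,\qquad\II(XY;\omega)\leq a+2\beta.
\end{equation}
For a subgroup $S\subseteq\Gamma$, write $i(S)=\log[\Gamma N_2:SN_2]$. Let $D\subseteq\fl$ be the image of $\Gamma'\cap N_2$ in $N_2/N_3$, and put $j=\dim(D+M)/M$. Let $Y_0$ be a further independent copy of $Y$. Let $\omega_0$ be the piece containing $(X,Y_0)$, with corresponding data $A_0',\Gamma_0',D_0,j_0$. Finally put $S=\Gamma'\cap\Gamma_0'$.

\emph{Step 1: the index of $S$.} The two quantities $\HH(\omega\mid Y)=\E\log(|A|/|A'|)$ and $\HH(\omega\mid X)=\E\log(|B|/|B'|)$ add up to $\HH(\omega)$. By Lemma \ref{spread}(ii), each of them is at least $a-\beta$, and so is $\HH(XW)$. Since $\omega$ determines $XW$, it follows that
\begin{equation}\label{extra}
\HH(\omega_0\mid Y_0,XW)=\HH(\omega\mid Y,XW)\leq4\beta.
\end{equation}
Hence $\E\log(|A|/|A'\cap A_0'|)=\HH(\omega,\omega_0\mid Y,Y_0)\leq a+8\beta$. The set $A'\cap A_0'$ lies in a left coset of $S$, and $\Gamma'\subseteq W$. Using Lemma \ref{spread}(ii) again, we obtain
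\begin{equation}\label{index}
a\leq i(\Gamma')\leq i(S),\qquad \E\,i(S)\leq a+O(\beta).
\end{equation}

\emph{Step 2: a lower bound for $q'$.} Let $V_1$ and $D_1$ be the images of $\Gamma\cap N_1$ and $\Gamma'\cap N_1$ in $N_1/N_2$. Squaring shows that $V\subseteq V_1$ and $D_1\subseteq D$. The image of $\Gamma'$ in $L/N_1$ has codimension at least $a$ in $V$. Therefore
\[ \dim V/(V\cap D)\leq\dim V_1/D_1\leq i(\Gamma')-a.\]
Next, $L_1$ is a powerful lattice containing $\Gamma'$, so $L'\subseteq L_1$. The group $4L_1$ is the preimage of $\fh$ in $N_2$. Thus
\begin{align*}
q'\geq\log[\Gamma':\Gamma'\cap4L_1]&=q-i(\Gamma')+\dim(D+\fh)/\fh\\
&\geq q-i(\Gamma')+j+a-\dim V/(V\cap D).
\end{align*}
By \eqref{index} we conclude that
\begin{equation}\label{qgain}
\E q'\geq q+\E j-O(\beta).
\end{equation}

\emph{Step 3: a lower bound for $j$.} Let $\widetilde M$ be the preimage of $M$ in $N_2$, which is normal in $L$. Put $\Delta=\Gamma_0'\widetilde M$. Given $\omega$ and $\omega_0$, the number of possibilities for the coset $\Delta Y$ is at most
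\[ [\Gamma':\Gamma'\cap\Delta]\leq[\Gamma'\widetilde M:S\widetilde M]\leq2^{i(S)-i(\Gamma')+j}.\]
Let $\lambda=(\omega,Y_0,\omega_0,\Delta Y)$. Since $Y_0$ is independent of $(X,Y)$, the bounds \eqref{small}, \eqref{extra} and \eqref{index} give
\[ \II(XY;\lambda)\leq\II(XY;\omega)+\HH(\lambda\mid\omega,Y_0)\leq a+\E j+O(\beta).\]

On the other hand, $\omega_0$ determines $X\Delta$. So $\lambda$ determines the set $X\Delta Y$, which contains $XY$. If $\mu$ is the law of $XY$, it follows that $\II(XY;\lambda)\geq-\E\log\mu(X\Delta Y)$. Now condition on $X=x$ and on $Y_0$. This fixes $\Delta$ and leaves $Y$ uniform. With new independent copies $X_*,Y_*$ of $X,Y$, Lemmas \ref{spread}(ii) and \ref{mix} give
\[ \E_Y\,\mu(x\Delta Y)=\PP\big((x^{-1}X_*)\,Y_*\,Y^{-1}\in\Delta\big)\leq2^{-(1-\delta)a-\alpha(D_0+M)/8}.\]
By \eqref{lip}, $\alpha(D_0+M)\geq\alpha(M)-j_0$, and $j_0$ has the same law as $j$. Jensen's inequality therefore yields
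\[ \II(XY;\lambda)\geq(1-\delta)a+\tfrac18(\alpha(M)-\E j).\]
Comparing the two bounds, we find that $\E j\geq\alpha(M)/9-O(\beta)$.

Since $\alpha(M)\geq a/(2C_0)$, \eqref{qgain} now gives
\[ \E q'-q\geq\frac{a}{18C_0}-O\Big(\delta a+\frac{d-\E d'}{\eta}\Big).\]
Fix $\delta$ so small that the term $O(\delta a)$ is at most $a/(36C_0)$, and then fix $\eta$. The second assertion follows, with $C_2=36C_0$ and a suitable $C_1$.
\end{proof}

From now on implied constants may depend on the absolute constants $\delta$ and $\eta$.

\begin{proposition}\label{find}
Suppose that a pair has $k\leq T$, where $T\geq1$. Let $\tau>0$ be smaller than a suitable absolute constant. Then there is a subpair of cost $O(T)$ which either satisfies $k'\leq k-\tau T$, or is good and satisfies $k'\leq k+O(\tau T)$.
\end{proposition}

\begin{proof}
By \eqref{reduce} there is a regular subpair $P_0$ whose cost $c$ satisfies $k_0+\eta c\leq k$. In particular $c=O(T)$. Given a regular $P_m$, stop if it is good or if $k_m\leq k-\tau T$. Otherwise Lemma \ref{step} provides $a_m\geq1$ and a regular subpair $P_{m+1}$ of $P_m$, of cost $c_m$, with
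\[ k_{m+1}+\tau\Psi_{m+1}+\eta(c_m-2a_m)_++\tau a_m\leq k_m+\tau\Psi_m.\]
Regular pairs have $|\Psi|=O(k)$. Summing, and using that $\tau$ is small, we get first $k_m=O(T)$ and then
\begin{equation}\label{sum}
k_m+\eta\sum_{i<m}(c_i-2a_i)_++\tau\sum_{i<m}a_i\leq k+O(\tau T).
\end{equation}
So the process stops, at some $P_m$ satisfying one of the two alternatives.

It remains to bound the cost when $m\geq1$. Since $k_{m-1}>k-\tau T$, the bound \eqref{sum} for $m-1$ gives $\sum_{i<m-1}a_i=O(T)$. Also $a_{m-1}\leq q_{m-1}=O(T)$. The bound \eqref{sum} for $m$ gives $\sum_{i<m}(c_i-2a_i)_+=O(T)$. Hence $\sum_{i<m}c_i=O(T)$.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{end}

Put $T=(1+\eps)\log K$. Let $\kappa$ be a small absolute constant, and let $\theta>0$ be small in terms of $\kappa$. Until these are fixed, implied constants do not depend on them.

Among the subpairs of $(A,A)$, choose $P_0$ maximising $(T-k)2^{\theta s/T}$, and put $\gamma=T-k_0$. The pair $(A,A)$ has $T-k\geq\eps\log K$. Hence $0<\gamma\leq T$, and the cost of $P_0$ is at most $\theta^{-1}T\log(1+1/\eps)$. By maximality, every subpair of $P_0$ of cost $c$ satisfies
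\begin{equation}\label{stable}
T-k'\leq\gamma\,2^{\theta c/T}.
\end{equation}

Apply Proposition \ref{find} to $P_0$ with $\tau=\kappa\gamma/T$. By \eqref{stable}, the first alternative would give $1+\kappa\leq2^{O(\theta)}$, which is false for small $\theta$. So $P_0$ has a good subpair $P_1=(A_1,B_1)$, of cost $O(T)$, with $k_1\leq k_0+O(\kappa\gamma)$. From here on $\Gamma,L,n,N_t,d_t$ refer to $P_1$. By Proposition \ref{digits}, $n=O(T)$.

For $t\geq2$ consider two random subpairs of $P_1$: the one from Lemma \ref{ball}, and the one from dissecting by cosets of $N_t$. This dissection has at most $2^{2nt}$ pieces, so it has $\E2^{2c}\leq2^{2nt}$. In both cases, therefore, the cost relative to $P_0$ satisfies $\E2^c\leq2^{O(tT)}$. Now \eqref{stable} and Jensen's inequality give $T-\E k'\leq\gamma2^{O(\theta t)}$, and so
\[ k_1-\E k'\leq O(\kappa\gamma)+\gamma(2^{O(\theta t)}-1)=O(\kappa\gamma2^{t/2}).\]
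This bounds $k_1-\E k'_t$ from above. By Lemma \ref{fibring} it also bounds $d_t$. Since $\sum_{t\geq2}2^{1-t}(t-2)=1$, Proposition \ref{digits} and \eqref{key} yield
\[ n\leq k_1+O\Big(\kappa\gamma\sum_{t\geq2}t^22^{-t/2}\Big)\leq k_0+O(\kappa\gamma).\]
Fix $\kappa$ so that the right side is at most $k_0+\gamma=T$, and then fix $\theta$.

The cost $c$ of $P_1$ relative to $(A,A)$ is $O(\log K\log(1/\eps))$, and $|B_1|\geq2^{-2c}|A|$. The set $B_1$ lies in a right coset of $\Gamma$. So if $A$ meets $N$ left cosets of $\Gamma$, then
\[ N|B_1|\leq|AB_1|\leq K|A|.\]
Thus $N\leq K2^{2c}=K^{O(\log(1/\eps))}$. Finally $\Gamma$ lies in the real span of $L$, which is a closed connected subgroup of dimension at most $n\leq T$. This proves Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{cor}]
The group $\Gamma$ just found lies in the rational span of $L$, so its Hirsch length is at most $T$.

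We may assume that $A$ generates $G$. There is then a descending chain of normal subgroups $G_i$, with trivial intersection, such that each $G/G_i$ is torsion-free nilpotent. For large $i$, the set $A$ injects into $G/G_i$. Apply the argument above in the real Malcev completion of $G/G_i$. The cosets of the resulting group $\Gamma$ partition $A$ into $K^{O(\log(1/\eps))}$ cells. After passing to a subsequence, this partition does not depend on $i$.

Let $H$ be generated by the elements $x^{-1}y$ with $x,y$ in a common cell. Each cell lies in a left coset of $H$. The groups $H/(H\cap G_i)$ have Hirsch length at most $T$, so these lengths are eventually constant. A surjection between finitely generated torsion-free nilpotent groups of equal Hirsch length is injective. So $H\cap G_i$ is eventually constant, hence trivial, and $H$ is as required.
\end{proof}

\section{Proof of Theorem \ref{lower}}\label{sec-lower}

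The example is built from a ball in a random Euclidean lattice. Sums of distinct points fall short of twice the radius, which saves translates. To cover the doubles $2x$ equally cheaply, we add slightly larger balls in the dilates of the lattice.

Put $n=\lfloor(1-2\eps)^{-1}\log K\rfloor$, $\lambda=2(1-2\eps)$ and $m=\lfloor\frac13\log(1/\eps)\rfloor$. For large $K$ we have $(1+\eps)\log K\leq(1-\eps)n$. On $\R^n$ write
\[ \|x\|^2=2\pi|x|^2/n,\qquad g_r(x)=e^{-\pi|x|^2/r^2}=e^{-n\|x\|^2/2r^2}.\]
For large $n$ there is a unimodular lattice $\Lambda\subset\R^n$ with the following two properties, where $C$ is absolute.
\begin{enumerate}
\item[(a)] Every subgroup of $\Lambda$ of rank $j$ has covolume at least $(n/C)^{j(n-j)/2n}$.
\item[(b)] $\frac12r^n\leq\sum_{x\in\Lambda}g_r(x-z)\leq2r^n$ for all $r\geq1.01$ and $z\in\R^n$.
\end{enumerate}
Indeed, a random lattice satisfies (a) with probability $1-o(1)$, by Shapira and Weiss \cite[Proposition 6.2]{sw}. By Siegel's mean value theorem \cite{siegel}, the sum of $e^{-\pi(1.01)^2|y|^2}$ over the non-zero dual vectors has mean $1.01^{-n}$. Whenever this sum is at most $\frac12$, Poisson summation gives (b).

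Let $B(r)=\{x\in\Lambda:\|x\|\leq r\}$. We have $g_r\geq e^{-n/2}$ on $B(r)$, and $g_{r/2}\leq e^{-3n/2}g_r$ on the rest of $\Lambda$. So (b) gives
\begin{equation}\label{count}
|B(r)|\leq2(\sqrt e\,r)^n\quad(r\geq1.01),\qquad |B(r)|\geq\tfrac14(r/2)^n\quad(r\geq3).
\end{equation}

\begin{lemma}\label{cover}
For $1.2\leq r\leq2^n$, the set $B(\lambda r)$ is covered by $\lambda^n2^{O(n^{3/4})}$ translates of $B(r)$.
\end{lemma}

\begin{proof}
Put $u=r(1-n^{-1/4})$ and $\mu=\lambda r/u$. Put $v=u\sqrt{1-\mu^{-2}}$, which is at least $1.03$ for small $\eps$ and large $n$. Choose $w\in\Lambda$ with probability proportional to $g_{\mu v}(w)$. For $z\in B(\lambda r)$, completing the square gives
\[ g_{\mu v}(w)\,g_u(z-w)=g_{\mu u}(z)\,g_v(z-w-\mu^{-2}z).\]
Let $b=\mu^{-4}\|z\|^2+v^2$. Since $\|z\|\leq\mu u$, we have $\mu^{-2}\|z\|^2\leq b\leq u^2$.

Weight the points $x\in\Lambda$ in proportion to $g_v(x-\mu^{-2}z)$. For $|h|$ below a small absolute constant, (b) shows that the mean of $\exp(hn\|x\|^2/u^2)$ is within a factor $4$ of its value for the continuous Gaussian. That value is $\exp(hnb/u^2+O(nh^2))$. By Markov's inequality, at least half of the weight lies on points with $\big|\|x\|^2-b\big|\leq n^{-1/4}u^2$. Such points lie in $B(r)$ and satisfy $g_u(x)\leq e^{n^{3/4}}g_{\mu u}(z)$. Taking $x=z-w$ in the identity above and using (b), we get
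\[ \PP(z-w\in B(r))\geq\tfrac18e^{-n^{3/4}}\mu^{-n}=\lambda^{-n}2^{-O(n^{3/4})}.\]
There are $2^{O(n^2)}$ points $z$. So $\lambda^n2^{O(n^{3/4})}$ independent choices of $w$ cover them all with positive probability.
\end{proof}

Now put $r_t=1.2\lambda^{m-t}$ and
\[ A=\bigcup_{t=0}^m2^t\cdot B(r_t),\]
where the dot denotes dilation. Every point of $A$ has norm at most $R=1.2\cdot2^m$. By (a), $\|x-y\|$ is bounded below by a positive absolute constant for distinct $x,y\in\Lambda$. Also $m4^m\eps$ is small when $\eps$ is. So distinct $x,y\in A$ satisfy
\[ \|x+y\|^2\leq4R^2-\|x-y\|^2\leq4R^2(1-2\eps)^{2m+2}=(\lambda r_0)^2.\]
Since $r_t=\lambda r_{t+1}$, it follows that
\[ A+A\subseteq\bigcup_{t=0}^m2^t\cdot B(\lambda r_t)\ \cup\ 2^{m+1}\cdot B(1.2).\]
The last set has at most $\lambda^n$ points by \eqref{count}, because $1.2\sqrt e<1.98$. By Lemma \ref{cover}, $A+A$ is therefore covered by $\lambda^n2^{O(n^{3/4})}$ translates of $A$. Discard those which miss $A+A$, and symmetrise. As $\log\lambda\leq1-2.8\eps$, at most $2^{(1-2\eps)n}\leq K$ translates result. So $A$ is a $K$-approximate subgroup.

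Let $H$ be a subspace of dimension at most $(1-\eps)n$. By (a), every rank $j$ subgroup of $\Lambda\cap H$ has covolume at least $Q^j$, where $Q=(n/C)^{\eps/2}$. Under this condition, the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{rsd} states that
\[ \sum_{x\in\Lambda\cap H}e^{-\pi\ell^2|x|^2/Q^2}\leq\tfrac32,\qquad\ell=10(\ln n+2).\]
By our lower bound on $\eps$, the number $Q$ exceeds every fixed power of $\log n$, while $R\leq\log n$. Hence $|B(2R)\cap H|\leq\frac32\exp(2nR^2\ell^2/Q^2)\leq2^n$. Each coset of $H$ thus contains at most $2^n$ points of $A$. But $r_0\geq2^m$, so $|A|\geq\frac14 2^{(m-1)n}$ by \eqref{count}. Therefore $A$ meets at least $\frac142^{(m-2)n}\geq K^{c_0\log(1/\eps)}$ cosets of $H$. This proves Theorem \ref{lower}.

\end{document}
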